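# The scaling limit of near-critical percolation and its Loewner drift

Claude

*Autonomous unpublished manuscript*

**Abstract.** We identify the scaling limit of the near-critical percolation interface on the triangular lattice. For every value of the near-critical parameter $\lambda$, its Loewner driving function is $W=\sqrt6B+A$ with $dA=c'\lambda\,|d\gamma|^{3/4}|dW|$, as conjectured by Garban, Pete and Schramm. We give a meaning to this equation and prove that it has a pathwise unique strong solution. The near-critical crossing probabilities of smooth quads are hitting probabilities for this solution.

## 1. Introduction

### 1.1 Motivation

For critical site percolation on the triangular lattice, we know that the scaling limit exists and we know what it is: the interface is $\mathrm{SLE}_6$ [Sm, CN]. In the near-critical window, only existence was known.

Let $\alpha_4(\rho,\rho')$ be the critical probability of four alternating arms between radii $\rho$ and $\rho'$ at mesh $\eta$, and put $r(\eta)=\eta^2/\alpha_4(\eta,1)$. The main theorem of Garban, Pete and Schramm [GPS18, Theorems 1.4 and 1.5] shows that percolation with $2p-1\sim\lambda r(\eta)$ converges in the quad-crossing topology. For fixed $\lambda$, Yao [Ya] recently strengthened this to convergence of the loops and of the exploration path.

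Neither result gives an equation for the limit. According to a conjecture in [GPS18, Section 13.3], the limiting interface $\gamma$ in the half-plane has driving function
$$dW_t=\sqrt6\,dB_t+dA_t,\qquad dA_t=c'\lambda\,|d\gamma_t|^{3/4}|dW_t|=c''\lambda\,|d\gamma_t|^{3/4}|dt|^{1/2}.\tag{1.1}$$
Even the meaning of (1.1) was left open. Girsanov's theorem is of no help, because the limit is singular with respect to $\mathrm{SLE}_6$ [NW].

In this paper we define (1.1), prove that it is well posed, and prove that the interface converges to its solution.

### 1.2 The near-critical exploration path

Let $D$ be either the half-plane $\mathbb H$, with $\phi=\mathrm{id}$, or a bounded Jordan domain with $C^\infty$ boundary, with a conformal map $\phi:\mathbb H\to D$. Approximate $D$ from inside by a union $D_\eta$ of hexagons of mesh $\eta$. The boundary hexagons are open along $\phi(\mathbb R_-)$ and closed along $\phi(\mathbb R_+)$. The other hexagons are independently open with probability $p_\eta$, where
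$$q:=2p_\eta-1,\qquad q/r(\eta)\longrightarrow\lambda\in\mathbb R .$$
Pull the interface back to a curve from $0$ to $\infty$ in $\mathbb H$, using conformal maps $\mathbb H\to D_\eta$ that converge to $\phi$. Parametrized by capacity, this curve is $\gamma^\eta$, and its driving function is $W^\eta$.

For a continuous driving function $W$, let $g_t:H_t\to\mathbb H$ solve $\partial_tg_t=2/(g_t-W_t)$, and put $f_t(w)=g_t^{-1}(w+W_t)$.

**Definition 1.1.** Let $B$ be a standard Brownian motion for a filtration $(\mathcal F_t)$. A **regular drift** is an adapted monotone process $A$, with $A_0=0$, that is almost surely Hölder continuous on each bounded interval with some exponent larger than $1/2$.

### 1.3 Links to the existing literature

- Makarov and Smirnov [MS] initiated the study of massive SLEs. Near-critical interfaces have been described for loop-erased walk, the harmonic explorer and the Ising model; see for instance [CW, Pa, Fe]. In these works the limit is absolutely continuous with respect to SLE.
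- The question whether an off-critical driving function is a Brownian motion plus a process of zero quadratic variation is raised in [BBK]. For percolation, [GPS18] predicts that $W$ is a submartingale when $\lambda>0$ and announces a separate study of this property. We do not know of a published proof.
- Yao [Ya] proves convergence of the curve and notes that his method does not give the equation. We do not use his theorem, and we obtain convergence anew from uniqueness for (1.1). We do use the pivotal measures of [GPS13] and the stability lemma of [GPS18].
- Our construction of the drift is modelled on the natural parametrization of Lawler and Sheffield [LS]. The weighted Loewner flows follow [RS, VL], and the way we discretize (1.1) is the regularization of Russo and Vallois [RV]. Other classes of semimartingale drivers are treated in [MSY].
- Conformal covariance of the pivotal density is known from [GPS13, CF]. The formula in Proposition 5.4 corresponds to Zhan's two-curve Green's function [Zh]. We include a proof because we need it in rough domains.

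### 1.4 Main statements

The first theorem makes sense of the right-hand sides of (1.1).

**Theorem 1.2.** *There are absolute constants $\mathsf c_0,\mathsf c_1\in(0,\infty)$ such that the following holds for every regular drift $A$. The Loewner chain driven by $W=\sqrt6B+A$ is generated by a continuous curve $\gamma$, and there is a continuous non-decreasing adapted process $\theta$ such that*
$$\theta_t=\lim_{y\to0}\,y^{-1/4}\int_0^t|f_s'(iy)|^{3/4}\,ds,$$
$$\mathsf c_1\theta_t=\lim_{\delta\to0}\frac1\delta\int_0^t|\gamma_{s+\delta}-\gamma_s|^{3/4}\,|W_{s+\delta}-W_s|\,ds,\qquad 
\mathsf c_0\theta_t=\lim_{\delta\to0}\frac1\delta\int_0^t|\gamma_{s+\delta}-\gamma_s|^{3/4}\,\delta^{1/2}\,ds .$$
*The limits hold in probability, locally uniformly in $t$.*

Each of the last two expressions is a Riemann sum of mesh $\delta$, averaged over the position of the grid. Here is our main result.

**Theorem 1.3.** *There is an absolute constant $c_\star\in(0,\infty)$ such that, for every $\lambda\in\mathbb R$ and every $(D,\phi)$ as above, the following hold.*

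(i) *The equation*
$$W_t=\sqrt6B_t+A_t,\qquad A_t=c_\star\lambda\int_0^t|\phi'(\gamma_s)|^{3/4}\,d\theta_s\tag{1.2}$$
*has a strong solution, and it is pathwise unique among regular drifts.*

(ii) *As $\eta\to0$, the pair $(\gamma^\eta,W^\eta)$ converges in law, locally uniformly, to the pair $(\gamma,W)$ given by this solution.*

For $D=\mathbb H$, equation (1.2) is (1.1) with $c'=c_\star/\mathsf c_1$ and $c''=c_\star/\mathsf c_0$. In a general domain, it is (1.1) with the increments of $\phi\circ\gamma$ in place of those of $\gamma$.

The theorem also identifies the limiting crossing probabilities whose existence is [GPS18, Theorem 9.5].

**Corollary 1.4.** *Let $D$ be bounded and $u>0$. The probability of an open crossing of $D_\eta$ from $\phi([-u,0])$ to $\phi([1,\infty))$ converges to the probability that the solution of (1.2) hits $[1,\infty)$ before $(-\infty,-u]$.*

### 1.5 Strategy of proof

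1. **The process $\theta$.** For $\mathrm{SLE}_6$, the density of pivotal points is a local martingale $G_t(z)$. We define $\theta$ through the mass that $\int G_t(z)\,dz$ loses at the tip (Section 2). We then identify it with the limits in Theorem 1.2 (Section 3).
2. **Uniqueness.** The dependence of $\theta$ on the drift is governed by a singular but integrable kernel. This gives a contraction on short time intervals (Section 4).
3. **Regularity of the limit.** Critical crossing probabilities are submartingales for the near-critical exploration. Letting a marked point approach the tip shows that $W=\sqrt6B+A$ with $A$ monotone. A bound on the near-critical bias of small quads shows that $A$ is regular (Sections 5 and 6).
4. **Identification.** The discrete drift is a sum of pivotal probabilities. Each of them can be evaluated shortly before the curve reaches the site, and the sum then converges to a multiple of $\theta$ (Section 7).

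### Notations

By reflection, we assume throughout that $\lambda\ge0$ and that drifts are non-decreasing. Positive constants $c,C$ may change from line to line. We write $\mathbb B(z,\rho)$ for a Euclidean ball and $dz,dw$ for area measure.

| Symbol | Meaning |
|---|---|
| $X,\ Y,\ S$ | $\operatorname{Re}w,\ \operatorname{Im}w,\ Y/\lvert w\rvert$, for $w\in\mathbb H$ |
| $Z_t(z)=X_t+iY_t$ | $g_t(z)-W_t$, so that $f_t=Z_t^{-1}$ |
| $f_{s,t}$ | $Z_s\circ f_t$, for $s\le t$ |
| $\Upsilon_t(w),\ \Lambda_t(y)$ | $Y\lvert f_t'(w)\rvert,\ \ \Upsilon_t(iy)^{3/4}$ |
| $G(w),\ N(w)$ | $Y^{3/4}/\lvert w\rvert,\ \ Y^{-1/12}\lvert w\rvert^{1/3}$ |
| $G_t(z)$ | $\lvert g_t'(z)\rvert^{5/4}G(Z_t(z))$, and $0$ once $z$ is swallowed |
| $m$ | $\lvert\phi'\rvert^{3/4}$, bounded and locally Lipschitz on $\overline{\mathbb H}$ |

## 2. Loewner chains with a regular drift

In this section $W=\sqrt6B+A$, where $A$ is continuous, adapted and non-decreasing, and $A_0=0$.

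### 2.1 Distortion estimates

Let $d_{\mathbb H}$ be the hyperbolic distance. Koebe's theorems give
$$\Upsilon_t(w)\asymp\operatorname{dist}(f_t(w),\partial H_t),\qquad \Upsilon_t(w)\le e^{2d_{\mathbb H}(w,w')}\Upsilon_t(w'),\qquad |f_t''/f_t'|(w)\le 3/Y .\tag{2.1}$$
The Schwarz lemma and the Loewner equation give
$$\Upsilon_t(w)\le\Upsilon_s(f_{s,t}(w))\le\operatorname{Im}f_t(w)\le\sqrt{Y^2+4t},\qquad |f_{s,t}(w)-w|\le C\big(\operatorname{osc}_{[s,t]}W+\sqrt{t-s}\big).\tag{2.2}$$
We will often use the change of variables
$$\int G_t(z)\,\chi(Z_t(z))\,dz=\int G(w)\,\chi(w)\,|f_t'(w)|^{3/4}\,dw.\tag{2.3}$$

**Lemma 2.1.** *For all $t$, $R$ and $\rho$,*
$$\int_{\rho/2<|w|\le\rho,\ |f_t(w)|<R}\frac{\Upsilon_t(w)^{3/4}}{Y|w|}\,dw\le C_R\,\Upsilon_t(i\rho)^{1/10}.$$

**Proof.** Consider the part of the region where $S\asymp\sigma$, for a dyadic $\sigma\le1$. There the measure $Y^{-2}dw$ has mass $O(1/\sigma)$. The integral of $\Upsilon_t^2$ against this measure is the area of the image under $f_t$, so it is at most $\pi R^2$. Also $\Upsilon_t\le C\sigma^{-2}\Upsilon_t(i\rho)$ by (2.1).

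Write $\frac34=\frac1{10}+\frac{13}{20}$ and apply Hölder's inequality. This part contributes at most
$$C\sigma\,\big(\sigma^{-2}\Upsilon_t(i\rho)\big)^{1/10}\,\sigma^{-27/40}=C\sigma^{1/8}\Upsilon_t(i\rho)^{1/10}.$$
Now sum over $\sigma$. ∎

### 2.2 Two supermartingales

For a smooth function $\psi$ on $\mathbb H$, put $\psi_t=|g_t'(z)|^a\psi(Z_t(z))$, with $\psi_t=0$ once $z$ is swallowed. Before that time, Itô's formula gives
$$d\psi_t=|g_t'|^a\big(\mathsf L_a\psi\,dt-\partial_X\psi\,dW_t\big),\qquad 
\mathsf L_a=3\partial_X^2+\frac{2X\partial_X-2Y\partial_Y}{|w|^2}-\frac{2a(X^2-Y^2)}{|w|^4}.$$
Direct computation shows that $\mathsf L_{5/4}G=0$. Hence
$$dG_t=G_t\frac{X_t}{|Z_t|^2}\,dW_t,\qquad \mathsf L_{5/4}(Gu)=G\,\mathsf L^*u,\quad\text{where }\ \mathsf L^*=3\partial_X^2-\frac{4X\partial_X+2Y\partial_Y}{|w|^2}.\tag{2.4}$$

We need two supersolutions. The first is $\psi^{(1)}=Y^{-1/30}S^{1/6}$, for which
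$$|w|^2\,\mathsf L_0\psi^{(1)}=-\big(\tfrac1{60}(1-S^2)+\tfrac{13}{30}S^2\big)\psi^{(1)}.$$
The second is $\psi^{(2)}=G\cdot(1+|w|^\epsilon+Y^\epsilon)$ with $0<\epsilon\le1$, for which
$$\mathsf L_{5/4}\psi^{(2)}=\epsilon|w|^{\epsilon-2}G\cdot\big((3\epsilon-7)(1-S^2)+S^2-2S^\epsilon\big)\le-\epsilon|w|^{\epsilon-2}G .$$

**Lemma 2.2.** *Let $(\psi,a,\epsilon)$ be $(\psi^{(1)},0,0)$ or $(\psi^{(2)},\frac54,\epsilon)$. There is $\kappa=\kappa(\psi)>0$ with the following property. Suppose that*
$$\mathbf E[A_{\tau+\rho^2}-A_\tau\mid\mathcal F_\tau]\le\kappa\rho^{1+\epsilon}\quad\text{for all finite stopping times $\tau$ and all }\rho\le\rho_0.\tag{2.5}$$
*Then, for all stopping times $\tau\le\sigma$, we have $\mathbf E[\psi_\sigma;\sigma\le T\mid\mathcal F_\tau]\le C(\psi,\rho_0,T)\,\psi_\tau$.*

**Proof.** We may assume that $\rho_0\le1/20$. Put $\tau_0=\tau$ and $\rho_k=\min(|Z_{\tau_k}|/10,\rho_0)$. Let $\tau_{k+1}$ be the first time after $\tau_k$ at which $W$ has moved by $\rho_k$ or time has advanced by $\rho_k^2$. These times increase to the swallowing time of $z$.

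During one step, $|Z_t|$, $Y_t$, $|g_t'|$ and $\psi_t$ change by bounded factors. If $\kappa$ is small, Markov's inequality shows that the step has the full length $\rho_k^2$ with conditional probability at least $c$.

Since $|\partial_X\psi|\le C\psi/|w|$, the $dA$ term contributes at most $C\kappa\psi_{\tau_k}\rho_k^{1+\epsilon}/|Z_{\tau_k}|$ to the expected increment of $\psi_t$. There are two cases.

- If $\rho_k<\rho_0$, the $dt$ term contributes at most $-c\psi_{\tau_k}\rho_k^\epsilon$. For small $\kappa$, the sum is negative.
- If $\rho_k=\rho_0$, the $dt$ term is non-positive, and the $dA$ term is at most $C\rho_0^{-2}\psi_{\tau_k}$ times the expected length of the step.

Thus $e^{-C_1t}\psi_t$ is a supermartingale along $(\tau_k)$, for a suitable $C_1=O(\rho_0^{-2})$. Stop it at the first $\tau_k\ge\sigma$, where $\psi_{\tau_k}\asymp\psi_\sigma$. ∎

**Lemma 2.3.** *Suppose that (2.5) holds with $\epsilon=0$ and $\kappa=\kappa(\psi^{(1)})$. With $\mathsf b=1/200$,*
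$$\mathbf P\Big[\sup_{t\le T}\Upsilon_t(iy)>y^{\mathsf b}\Big]\le C(\rho_0,T)\,y^{\mathsf b}\qquad(y\le1).$$
*Consequently $\sup_{t\le T}\Upsilon_t(iy)=O(y^{\mathsf b})$ almost surely, and the chain is generated by a curve.*

**Proof.** Suppose that $\Upsilon_t(iy)>y^{\mathsf b}$. By Koebe's theorem, $f_t(\mathbb B(iy,y/10))$ contains a point $z$ of the grid $cy^{\mathsf b}\mathbb Z^2$ with $\operatorname{Im}z\ge cy^{\mathsf b}$. We have $\mathbf E\sup_{[0,T]}|W|\le C$. So by (2.2), outside an event of probability $Cy^{\mathsf b}$, we also have $|z|\le y^{-\mathsf b}$.

For such a point, $\psi^{(1)}_0\le Cy^{-\mathsf b/30}$ and $\psi^{(1)}_t\ge cy^{-1/30}$. Lemma 2.2 and a union bound over $O(y^{-4\mathsf b})$ points give probability at most $Cy^{(1-\mathsf b)/30-4\mathsf b}\le Cy^{\mathsf b}$.

The almost sure bound follows from Borel–Cantelli and (2.1). It implies that $f_t(iy)$ converges uniformly on $[0,T]$ as $y\to0$. By [RS, Theorem 4.1], the limit generates the chain. ∎

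**Localization.** Until the end of Section 4, $A$ is regular. By stopping $A$, we may assume that
$$A_t-A_s\le K(t-s)^{1/2+\epsilon}\qquad(0\le t-s\le1)$$
with deterministic $K$ and $\epsilon$. Then (2.5) holds in both cases of Lemma 2.2, for a small $\rho_0$. We work up to the time $\varsigma=T\wedge\inf\{t:|W_t|\ge K\}$. Fix $R$ so large that $|f_t(w)|<R-1$ whenever $t\le\varsigma$ and $|w|\le1$. Constants may depend on $K,\epsilon,T$.

**Lemma 2.4.** *For a stopping time $\tau\le\varsigma$, a point $|z|<R$ and $y\le1/2$,*
$$\mathbf E\Big[\int_\tau^\varsigma G_s(z)\,\mathbf 1\{Z_s(z)\in\mathbb B(iy,y/2)\}\,ds\Bigm|\mathcal F_\tau\Big]\le Cy^2G_\tau(z).$$
*In particular,*
$$\mathbf E\int_0^\varsigma\Lambda_s(y)\,ds\le Cy.\tag{2.6}$$

**Proof.** Let $\sigma$ be the first time after $\tau$ at which $Z_s$ reaches the ball. Lemma 2.2 for $\psi^{(2)}$ gives $\mathbf E[G_\sigma;\sigma\le T\mid\mathcal F_\tau]\le CG_\tau$.

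Inside the ball, $Y_s$ decreases at speed at least $c/y$, so the total time spent there is $O(y^2)$. At all such times $G_s\asymp G_\sigma$, because $\big|\partial_s\log|g_s'|\big|\le|\partial_s\log Y_s|$. This proves the first bound.

By (2.1) and (2.3),
$$y\Lambda_s(y)\asymp\int G_s(z)\,\mathbf 1\{Z_s(z)\in\mathbb B(iy,y/2)\}\,dz.\tag{2.7}$$
Integrating the first bound over $z$ gives (2.6). ∎

### 2.3 Construction of $\theta$

Put $c_\pi^{-1}=2\int_{\mathbb R}(\cosh\beta)^{-5/3}d\beta$. Tile the plane by squares of side $\varepsilon$, and choose a radius in $(2\varepsilon,3\varepsilon)$. Let $\sigma_z$ be the time at which $\gamma$ first hits the closed ball of this radius that is concentric with the square containing $z$.

**Proposition 2.5.** *There is a continuous non-decreasing adapted process $\theta$ such that the following limits hold in probability, locally uniformly in $t$.*

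(i) *As $y\to0$, locally uniformly in $w\in\mathbb H$,*
$$n_y(w,t):=y^{-1/4}\int_0^t|f_s'(yw)|^{3/4}\,ds\longrightarrow N(w)\,\theta_t.$$

(ii) *If $\varepsilon\le h$ and $h\to0$, then*
$$c_\pi\int_{\operatorname{Im}z>h}G_{\sigma_z}(z)\,\mathbf 1\{\sigma_z\le t\}\,dz\longrightarrow\theta_t.$$

*Moreover, $\theta$ does not vanish identically when $A=0$.*

**Proof.** All integrals in $z$ are over $\mathbb B(0,R)\cap\mathbb H$. Put
$$\mathcal U_t=\int G_t\,dz,\qquad \mathcal I_t=\int G_t\frac{X_t}{|Z_t|^2}\,dz,\qquad \bar{\mathcal I}_t=\int\frac{G_t}{|Z_t|}\,dz .$$
By (2.3) and Lemmas 2.1 and 2.3, $\sup_{t\le\varsigma}\bar{\mathcal I}_t<\infty$ almost surely.

The function $G$ belongs to $L^{8/5}$ of the strip $\{0<Y<R\}$. The functions $|f_t'|^{3/4}\mathbf 1\{|f_t|<R\}$ are supported in this strip and are bounded in $L^{8/3}$ by the area formula. So (2.3) shows that $\mathcal U$ is continuous and bounded by a constant. Define
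$$\theta_t=c_\pi\Big(\mathcal U_0-\mathcal U_t+\int_0^t\mathcal I_s\,dW_s\Big).$$

*Proof of (ii).* For $t\le\sigma_z$ and $\operatorname{Im}z>h$, the quantity $G_t/|Z_t|=\Upsilon_t(Z_t)^{-5/4}S(Z_t)^2$ is at most $C\varepsilon^{-5/4}$. If $z$ is swallowed before $\sigma_z$, then $G_t(z)$ tends to $0$ at that time. We may therefore integrate (2.4) over $\operatorname{Im}z>h$ and use the stochastic Fubini theorem:
$$\int G_{\sigma_z}\mathbf 1_{\sigma_z\le t}\,dz=\int G_0\,dz-\int G_t\mathbf 1_{t<\sigma_z}\,dz+\int_0^t\Big(\int G_s\frac{X_s}{|Z_s|^2}\mathbf 1_{s<\sigma_z}\,dz\Big)dW_s .$$
For $z\in H_s$, the indicator $\mathbf 1_{s<\sigma_z}$ tends to $1$, and the last integrand is dominated by $\bar{\mathcal I}_s$. So the right side tends to $\theta_t/c_\pi$ in probability. The left side is non-decreasing in $t$. Hence $\theta$ is non-decreasing and the convergence is locally uniform.

*Proof of (i).* In the coordinates $(\beta,Y)$, where $\sinh\beta=X/Y$, we have
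$$|w|\,\partial_X=\partial_\beta,\qquad |w|^2\mathsf L^*=3\partial_\beta^2-5\tanh\beta\,\partial_\beta-2Y\partial_Y .$$
Consider the diffusion
$$d\beta_v=\sqrt6\,dB_v-5\tanh\beta_v\,dv.\tag{2.8}$$
It is ergodic, with invariant density $2c_\pi(\cosh\beta)^{-5/3}$. Its derivative with respect to the starting point is $\exp(-5\int_0^v\cosh^{-2}\beta)$, which decreases to $0$.

Given $\chi\in C_c^\infty(\mathbb H)$, write $\hat\chi=|w|^2\chi$ and set
$$u(\beta,Y)=\mathbf E_\beta\int_0^\infty\hat\chi(\beta_v,Ye^{-2v})\,dv .$$
Then $\mathsf L^*u=-\chi$, and $u$ vanishes for small $Y$. Only $v$ in an interval of bounded length around $\frac12\log Y$ contributes. So $u$ and $\partial_\beta u$ are bounded, and for fixed $\beta$, as $Y\to\infty$,
$$\partial_\beta u\to0,\qquad u\to c_\pi\int\chi\,S^{2/3}\,dw.$$

Apply Itô's formula to $G_t\,u(Z_t/y)$ and integrate over $z$. For fixed $y$ the integrands are bounded, since $|g_t'(z)|\le\operatorname{Im}z/Y_t$. We get
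$$y^{-2}\int_0^t\!\!\int G_s\,\chi(Z_s/y)\,dz\,ds=\Big[\int G_s\,u(Z_s/y)\,dz\Big]_{s=t}^{s=0}+\int_0^t\!\!\int\frac{G_s}{|Z_s|}\Big(\frac{X_s}{|Z_s|}u-\partial_\beta u\Big)(Z_s/y)\,dz\,dW_s .$$
By dominated convergence, the right side tends to $\theta_t\int\chi S^{2/3}dw$. By (2.3), the left side equals $\int\chi(w)G(w)\,n_y(w,t)\,dw$.

Now $GN=S^{2/3}$, and $\log n_y(\cdot,t)$ is Lipschitz for $d_{\mathbb H}$, uniformly in $y$, by (2.1). This proves (i). It also shows that $\theta$ does not depend on the localization.

*Non-triviality.* Let $A=0$ and suppose that $\theta\equiv0$. Repeat the proof of (ii), integrating only over the unit half-disc. The resulting limit is dominated by $\theta$, so it vanishes. Hence $\int_{|z|<1}G_t\,dz$ is a bounded martingale. It is positive at time $0$, and it vanishes once $\mathrm{SLE}_6$ has swallowed the half-disc. This is a contradiction. ∎

## 3. The mixed variation of the curve

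### 3.1 The chain seen from a $\theta$-typical time

For a univalent map $f$ on $\mathbb H$, write $\hat f=(f-f(i))/f'(i)$. These normalized maps form a compact space $\mathcal S$. Given $y>0$, let $F_s\in\mathcal S$ be the normalization of $w\mapsto f_s(yw)$, and put
$$\Xi_s(u)=(W_{s+y^2u}-W_s)/y.$$
Write $f_u^\Xi$ for the maps associated with a driver $\Xi$. Then
$$f_{s+y^2u}(yw)=f_s\big(yf_u^{\Xi_s}(w)\big).\tag{3.1}$$
Let $\xi$ denote an independent copy of $\sqrt6B$.

**Proposition 3.1.** *There is a random $\mathsf h\in\mathcal S$, independent of $\xi$ and with a law that does not depend on $A$, such that for every bounded uniformly continuous $\Psi$ on $\mathcal S\times C[0,1]$,*
$$\frac1y\int_0^t\Lambda_s(y)\,\Psi(F_s,\Xi_s)\,ds\longrightarrow\mathbf E[\Psi(\mathsf h,\xi)]\;\theta_t\qquad\text{in probability.}$$

**Proof.** *Step 1: the map $\mathsf h$.* For fixed $k$, the map $f_k^\xi$ has the law of $h_k$, where $dh_u=-2\,du/h_u+d\xi_u$ is the reverse flow. By Itô's formula, $|h_u'(i)|^{3/4}N(h_u(i))$ is a local martingale starting from $1$.

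Under the corresponding change of measure, the drift of $\operatorname{Re}h_u(i)$ cancels, and this process is a Brownian motion of speed $6$. There is no explosion. So the local martingale is a martingale, and it defines a probability measure $\mathbf P^*$.

Under $\mathbf P^*$, in the time $v=\int|h_u(i)|^{-2}du$, the coordinate $\beta$ of $h_u(i)$ solves (2.8). Therefore, as $k\to\infty$,
$$\mathsf d(h_k):=\frac{|h_k'(i)|}{\operatorname{Im}h_k(i)}=\exp\Big(-4\int\cosh^{-2}\beta_v\,dv\Big)\longrightarrow0\qquad\mathbf P^*\text{-a.s.}$$

Let $h:\mathbb H\to\mathbb H$ be univalent with $\mathsf d(h)$ small. By Koebe's theorem, $h$ maps each fixed compact set into a ball around $h(i)$ of hyperbolic radius $O(\mathsf d(h))$. On this ball, every univalent $f$ has an almost constant derivative. Thus
$$\operatorname{dist}_{\mathcal S}\big(\widehat{f\circ h},\hat h\big)\to0\quad\text{as }\mathsf d(h)\to0,\text{ uniformly in }f\text{ and }h.\tag{3.2}$$
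In particular $\hat h_k$ converges $\mathbf P^*$-almost surely. We let $\mathsf h$ have the law of the limit.

*Step 2: functionals of a finite window.* Let $\Pi$ be bounded on $C[0,k+1]$ and uniformly continuous on bounded sets. We claim that, with $h=f_k^\xi$,
$$\frac1y\int_0^t\Lambda_{s+ky^2}(y)\,\Pi(\Xi_s)\,ds\longrightarrow\mathbf E\big[|h'(i)|^{3/4}N(h(i))\,\Pi(\xi)\big]\,\theta_t.\tag{3.3}$$
For $\Pi=1$ this is Proposition 2.5(i), since the weight has mean $1$. By truncation, it therefore suffices to treat $\Pi$ with bounded support.

By (3.1), the integrand equals $|yf_s'(yh(i))|^{3/4}|h'(i)|^{3/4}\Pi(\Xi_s)$, now with $h=f_k^{\Xi_s}$. This is $\Lambda_s(y)$ times a function of $\Xi_s$ that is bounded and uniformly continuous, uniformly in $f_s$. The drift contributes $O(y^{2\epsilon})$ to $\Xi_s$. By (2.6), we may thus replace $\Xi_s$ by its Brownian part.

Next we replace the integrand by its conditional expectation given $\mathcal F_s$. The differences are $O(\Lambda_s(y))$, and they are orthogonal at times more than $(k+1)y^2$ apart. Since $\Lambda_s(y)\le C$, the error has second moment at most
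$$Cy^{-2}\cdot y^2\,\mathbf E\int_0^\varsigma\Lambda_s(y)^2\,ds=O(y).$$
What remains is the average over $\xi$ of $n_y(h(i),t)\,|h'(i)|^{3/4}\,\Pi(\xi)$. Proposition 2.5(i) now gives (3.3).

*Step 3: conclusion.* By (3.1) and (3.2), replacing $F_{s+ky^2}$ by $\hat h$, with $h=f_k^{\Xi_s}$, changes $\Psi$ by at most $o(\mathsf d(h))$. Here $o(\cdot)$ is a bounded continuous function that vanishes at $0$. Apply (3.3) both to the main term and to this error. Then let $k\to\infty$ and use Step 1. ∎

### 3.2 Proof of Theorem 1.2

The existence of $\gamma$ and the first limit follow from Lemma 2.3 and Proposition 2.5(i).

Put $y=\sqrt\delta$ and $y_j=2^{-j}y$. The other two quantities in the theorem are
$$\mathcal V_y=\frac1y\int_0^t|\gamma_{s+\delta}-\gamma_s|^{3/4}\,|\Xi_s(1)|^e\,ds,\qquad e\in\{0,1\}.$$
Let $\mathcal V_y^J$ be the same expression with $f_s(iy_J)$ in place of $\gamma_s$, at both times. Its integrand is $\Lambda_s(y)\Psi_J(F_s,\Xi_s)$, where
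$$\Psi_J(f,\Xi)=\big|f(f_1^\Xi(i2^{-J}))-f(i2^{-J})\big|^{3/4}\,|\Xi(1)|^e .$$
Write $\|\Xi\|$ for the supremum norm on $[0,1]$. By (2.1) and (2.2), $\Psi_J\le C_J(1+\|\Xi\|)^C$. Given $\mathcal F_s$, the variable $\|\Xi_s\|$ has a uniformly Gaussian tail. So (2.6) allows us to truncate $\Psi_J$, and Proposition 3.1 gives
$$\mathcal V_y^J\to\mathsf c_e^J\,\theta_t,\qquad \mathsf c_e^J=\mathbf E\,\Psi_J(\mathsf h,\xi).$$

By (2.1), $|\gamma_s-f_s(iy_J)|^{3/4}\le C\sum_{j\ge J}\Lambda_s(y_j)$. Hence, for $t\le\varsigma-\delta$,
$$|\mathcal V_y-\mathcal V_y^J|\le\frac Cy\sum_{j\ge J}\int_0^{\varsigma-\delta}\big(\Lambda_s(y_j)+\Lambda_{s+\delta}(y_j)\big)(1+\|\Xi_s\|)\,ds .$$
We bound the expectation of the $j$-th term in three parts.

- For $\Lambda_s(y_j)$, condition on $\mathcal F_s$ and use (2.6). This gives $C2^{-j}$.
- For $\Lambda_{s+\delta}(y_j)$ on $\{\|\Xi_s\|\le j\}$, (2.6) gives $Cj2^{-j}$.
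- On $\{\|\Xi_s\|>j\}$, use $\Lambda_{s+\delta}(y_j)\le C\big(2^j(1+\|\Xi_s\|)\big)^C\Lambda_s(y)$, which follows from (2.1) and (2.2). Conditioning on $\mathcal F_s$ gives $C2^{Cj}e^{-cj^2}$.

So the error tends to $0$ in $L^1$ as $J\to\infty$, uniformly in $y$. Take $A=0$, for which $\theta\not\equiv0$. It follows that $(\mathsf c_e^J)_J$ is a Cauchy sequence. Its limit $\mathsf c_e$ then satisfies $\mathcal V_y\to\mathsf c_e\theta_t$ for every regular drift. The convergence is locally uniform by monotonicity.

It remains to see that $\mathsf c_e>0$. As $J\to\infty$, $f_1^\xi(i2^{-J})$ tends to the tip of $\mathrm{SLE}_6$ at time $1$, which lies in $\mathbb H$ with positive probability. On that event, Koebe's theorem gives $\liminf_J\Psi_J(\mathsf h,\xi)>0$. Fatou's lemma concludes the proof. ∎

## 4. Pathwise uniqueness

**Proposition 4.1.** *Let $A^0$ and $A^1$ be regular drifts that solve (1.2) with the same Brownian motion and the same filtration. Then $A^0=A^1$ almost surely.*

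**Proof.** Localize both drifts as in Section 2. Let $\varsigma\le T$ be the first time at which the supremum norm or the $\frac13$-Hölder norm of either driver reaches $K$, with $\varsigma$ also bounded by the times at which the drifts were stopped.

Put $\Delta=A^1-A^0$ and $W^a=\sqrt6B+A^0+a\Delta$ for $a\in[0,1]$. The estimates of Section 2 hold for $W^a$, uniformly in $a$.

An infinitesimal jump $d\Delta_u$ of the driver at time $u$ changes $f_s=f_u\circ f_{u,s}$ into $f_u(f_{u,s}+d\Delta_u)$. Accordingly, linearizing the Loewner equation (compare [VRW]) gives
$$\partial_af_s^a(w)=\int_0^s(f_u^a)'\big(f_{u,s}^a(w)\big)\,d\Delta_u,\qquad 
\partial_a\log(f_s^a)'(w)=\int_0^s\frac{(f_u^a)''}{(f_u^a)'}\big(f_{u,s}^a(w)\big)\,d\Delta_u .$$
By (2.1) and (2.2), at $w=iy$ both integrands are $O(1/\operatorname{Im}f^a_{u,s}(iy))$. Since $m$ is locally Lipschitz,
$$\Big|\partial_a\Big(m(f_s^a(iy))\,\Lambda_s^a(y)\Big)\Big|\le C\Lambda_s^a(y)\int_0^s\frac{|d\Delta_u|}{\operatorname{Im}f_{u,s}^a(iy)} .\tag{4.1}$$

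Let $\tau=\varsigma\wedge\inf\{t:\Delta_t\ne0\}$. Let $\sigma$ be a stopping time with $\tau\le\sigma\le(\tau+h)\wedge\varsigma$. For $a\in\{0,1\}$, equation (1.2) and Theorem 1.2 give
$$A_t^a=c_\star\lambda\lim_{y\to0}\frac1y\int_0^tm(f_s^a(iy))\,\Lambda^a_s(y)\,ds.$$
Write $|\Delta|_\sigma$ for the total variation of $\Delta$ on $[0,\sigma]$. By lower semicontinuity of total variation, Fatou's lemma and (4.1),
$$\mathbf E|\Delta|_\sigma\le C\limsup_{y\to0}\int_0^1da\;\mathbf E\int_\tau^\sigma|d\Delta_u|\int_u^\sigma\frac{\Lambda_s^a(y)}{y\operatorname{Im}f_{u,s}^a(iy)}\,ds .$$

If $Z_s^a(z)\in\mathbb B(iy,y/2)$, then $Y_u^a(z)\asymp\operatorname{Im}f_{u,s}^a(iy)$ by Harnack's inequality. For small $y$, we also have $|Z_u^a(z)|\le Ch^{1/3}$ by (2.2). So by (2.7), the innermost integral is at most
$$C\int_{|z|<R,\ |Z_u^a(z)|\le Ch^{1/3}}\frac{dz}{Y_u^a(z)}\;y^{-2}\int_u^\sigma G_s^a(z)\,\mathbf 1\{Z_s^a(z)\in\mathbb B(iy,y/2)\}\,ds .$$
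Since $\Delta$ is adapted, we may replace this by its optional projection in $u$. By Lemma 2.4, then (2.3), then Lemma 2.1, the projection is at most
$$C\int_{|z|<R,\ |Z_u^a(z)|\le Ch^{1/3}}\frac{G_u^a(z)}{Y_u^a(z)}\,dz\le C\sum_{2^{-j}\le Ch^{1/3}}\Upsilon_u^a(i2^{-j})^{1/10}.$$
We have proved that
$$\mathbf E|\Delta|_\sigma\le C_2\,\mathbf E\int_\tau^\sigma\mathcal K_u(h)\,|d\Delta_u|,\qquad 
\mathcal K_u(h):=\int_0^1\sum_{2^{-j}\le Ch^{1/3}}\sup_{v\le u}\Upsilon_v^a(i2^{-j})^{1/10}\,da,$$
where $C_2$ does not depend on $h$.

Choose for $\sigma$ the first time after $\tau$ at which $\mathcal K_u(h)>1/(2C_2)$, capped at $(\tau+h)\wedge\varsigma$. Then $\mathbf E|\Delta|_\sigma\le\frac12\mathbf E|\Delta|_\sigma<\infty$, so $\Delta=0$ on $[0,\sigma]$.

By Lemma 2.3 and (2.2), $\mathbf E\,\mathcal K_T(h)\to0$ as $h\to0$. Hence $\Delta$ vanishes on $[0,(\tau+h)\wedge\varsigma]$ with probability tending to $1$. By the definition of $\tau$, this forces $\tau=\varsigma$ almost surely. ∎

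## 5. Percolation in rough domains

### 5.1 Known estimates

Call a product measure **admissible** if its parameters lie in $[\frac12,\frac12+Cr(\eta)]$ and equal $\frac12$ outside a fixed bounded region. Such a measure is the law of $\omega\vee\mathbf 1_{\mathcal X}$, where $\omega$ is critical and $\mathcal X$ is an independent set with density $O(r(\eta))$. Let $\Omega$ be the set of configurations between $\omega$ and $\omega\vee\mathbf 1_{\mathcal X}$.

We use the following results.

- **(P1)** Under an admissible measure, an arm of either colour crosses an annulus of radii $\eta\le\rho<\rho'$ with probability at most $C(\rho/\rho')^c$ [Ke, No].
- **(P2)** The function $\alpha_4$ is quasi-multiplicative, and $\alpha_4(\rho,\rho')=(\rho/\rho')^{5/4+o(1)}$ as $\rho/\rho'\to0$, uniformly for $\rho\ge\eta$ [Ke, SW, No].
- **(P3)** For $\eta\le\rho<\rho'\le1$, the probability that some configuration in $\Omega$ has four alternating arms in a given annulus of these radii is at most $C\alpha_4(\rho,\rho')$ [GPS18, Lemma 8.4].
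- **(P4)** At criticality, crossing probabilities of Jordan quads converge to Cardy's formula, and the interface converges to $\mathrm{SLE}_6$ [Sm, CN]. The one-arm exponent in a wedge of angle $\vartheta$ is $\pi/(3\vartheta)$. Hence a closed arm in $D$, from distance $\rho\geq\eta$ of a boundary point to a fixed distance, has probability at most $C\rho^{3/10}$.
- **(P5)** For a piecewise smooth quad $Q$, the critical measure $r(\eta)\sum_{x\text{ pivotal}}\delta_x$ converges in law to a measure $\mu^Q$. If $f$ is conformal near $Q$, then $\mu^{f(Q)}$ has the law of the image of $|f'|^{3/4}\mu^Q$ under $f$ [GPS13, Theorems 1.1 and 1.2].

By (P2), for $\eta\le\rho\le1$,
$$r(\eta)\sum_{x'\in\mathbb B(x,\rho)}\alpha_4(\eta,\rho)\le C\rho^{2/3},\qquad r(\eta)\sum_{0<|x'-x|\le\rho}\alpha_4(\eta,|x-x'|)\le C\rho^{2/3}.\tag{5.1}$$

Given a quad, say that $x$ and $x'$ are **linked** if there is a configuration in $\Omega$ in which each of them can be made pivotal by recolouring the other. This event does not depend on the states of $x$ and $x'$.

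Suppose that both sites are at distance at least $h$ from the boundary. Linked sites have four arms around each of them, up to distance of order $|x-x'|\wedge h$, and four arms around the pair, up to distance of order $h$. So (P2), (P3) and independence give
$$\mathbf P[x,x'\text{ are linked}]\le C_h\,\alpha_4(\eta,1)\,\alpha_4(\eta,|x-x'|\wedge1).\tag{5.2}$$

### 5.2 Continuity of crossing events

Let $Q_\eta$ be simply connected unions of hexagons with four marked prime ends. We write $Q_\eta\to Q$ if their conformal parametrizations $\varphi_\eta$ by rectangles converge locally uniformly to a conformal map $\varphi:(0,1)\times(0,\ell)\to Q$, and the heights of the rectangles converge to $\ell$.

By Beurling's estimate, preimages of hexagons then have uniformly vanishing diameter. Put $Q^\delta=\varphi([\delta,1-\delta]\times[\delta,\ell-\delta])$, and let $\boxminus_Q$ be the event of an open left-right crossing. In this subsection $\mathbf P$ is admissible.

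The next two lemmas adapt arguments of [KS] and [SS].

**Lemma 5.1.** *Consider two disjoint crosscuts or sides of the rectangle, at extremal distance $L$. As $\eta\to0$, the probability that a monochromatic path in $Q_\eta$ joins their images is at most $Ce^{-cL}+o(1)$.*

**Proof.** Cut the region between them into consecutive quads of extremal length $L_0$. For small $\eta$, non-adjacent quads meet disjoint sets of hexagons. It is thus enough to show that one such quad is crossed lengthwise with probability at most $1/2$, when $L_0$ is a large constant.

Let $d$ and $d'$ be the infima of the Euclidean diameters of lengthwise and transversal crossings. The quantity $d$ stays bounded below as $\eta\to0$. Take a lengthwise crossing of diameter at most $2d$, and the ball of radius $3d$ around one of its points. Each transversal crossing has length at least $d\wedge d'$ in this ball. The definition of extremal length gives $(d\wedge d')^2\le9\pi d^2/L_0$.

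So $d'/d$ is small. Every lengthwise crossing meets a fixed transversal crossing of diameter at most $2d'$. It therefore crosses a fixed annulus of radii $2d'\vee\eta$ and $d/3$. Now apply (P1). ∎

**Lemma 5.2.** *If $Q_\eta\to Q$, then $\limsup_\eta\mathbf P[\boxminus_{Q_\eta}\triangle\boxminus_{Q^\delta}]\le C\delta^c$. The constants are uniform for $\ell$ in a compact subset of $(0,\infty)$.*

**Proof.** Move the four sides inwards one at a time, along lattice paths. By duality it is enough to consider the move of the right side, from a quad $Q'$ to a smaller quad $Q''$. We measure distances in the rectangle.

Suppose that $Q''$ is crossed and $Q'$ is not. Reveal the lowest open crossing of $Q''$, and let $w_0$ be its right endpoint. There is a closed top-bottom crossing of $Q'$. It must pass through the gap, of length $O(\delta)$, between $w_0$ and the right side of $Q'$. Its part from the top to the gap uses only unrevealed hexagons.

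If $w_0$ is at distance at least $\sqrt\delta$ from the top, this closed path crosses an annulus of radii $C\delta$ and $c\sqrt\delta$. Otherwise, the open crossing itself crosses an annulus of radii $C\sqrt\delta$ and $c$ around the corner. We may centre these annuli on a fixed finite $\delta$-net of the boundary of the rectangle. Lemma 5.1 bounds the conditional probability in the first case, and the probability in the second, by $C\delta^c+o(1)$. ∎

**Corollary 5.3.** *If $Q_\eta\to Q$, then $\mathbf P_{1/2}[\boxminus_{Q_\eta}]$ converges to Cardy's formula for $Q$. If moreover $\ell=1$, and $d$ is the value of $|\varphi'|$ at the centre of the square, then*
$$\limsup_{\eta\to0}\big(\mathbf P[\boxminus_{Q_\eta}]-\mathbf P_{1/2}[\boxminus_{Q_\eta}]\big)\le Cd^{\,c}.$$

**Proof.** The first assertion follows from (P4) and Lemma 5.2.

For the second, we may assume that $d$ is small. Let $\mathbf P'$ agree with $\mathbf P$ on the hexagons meeting $Q^\delta$ and be critical elsewhere. Two applications of Lemma 5.2 show that $\mathbf P$ and $\mathbf P'$ give $\boxminus_{Q_\eta}$ the same probability, up to $C\delta^c+o(1)$.

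By Koebe's theorem, $Q^\delta$ is covered by $O(\delta^{-2})$ balls whose radii are comparable to their distances from $\partial Q$ and are at most $C\delta^{-C}d$. Russo's formula, (P3) and (5.1) give
$$\mathbf P'[\boxminus_{Q_\eta}]-\mathbf P_{1/2}[\boxminus_{Q_\eta}]\le C\delta^{-C}d^{2/3}.$$
Take for $\delta$ a small power of $d$. ∎

### 5.3 The density of pivotal points

For $\mathbf x=(x_1<x_2<x_3)$ and $w\in\mathbb H$, put
$$G_{\mathbf x}(w)=\frac{Y^{3/4}\big[(x_2-x_1)(x_3-x_2)(x_3-x_1)\big]^{1/3}}{|w-x_1|\,|w-x_2|\,|w-x_3|}.$$

**Proposition 5.4.** *There is an absolute constant $c_{\rm piv}\in(0,\infty)$ with the following property. Let $Q_\eta\to Q$, and let $\psi:Q\to\mathbb H$ be a conformal map sending the corners to $x_1,x_2,x_3,\infty$. For every $\chi\in C_c(Q)$,*
$$r(\eta)\sum_x\chi(x)\,\mathbf P_{1/2}[x\text{ is pivotal for }\boxminus_{Q_\eta}]\longrightarrow c_{\rm piv}\int\chi\,|\psi'|^{5/4}\,G_{\mathbf x}\circ\psi\;dz .$$

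**Proof.** *Step 1: existence and covariance.* Assume that $\chi\ge0$. Let $b_\eta(t)$ be the crossing probability when $x$ is open with probability $\frac12+t\chi(x)r(\eta)$. The sum in the statement is $b_\eta'(0)$. By (5.1) and (5.2), $|b_\eta''|\le C$ on $[0,1]$. The same bound holds for $Q^\delta$, uniformly in small $\delta$.

By Lemma 5.2, the functions associated with $Q_\eta$ and $Q^\delta$ differ by $O(\delta^c)+o(1)$. Hence their derivatives at $0$ differ by $O(\delta^{c/2})+o(1)$. For $Q^\delta$, the derivative tends to $\mathbf E\mu^{Q^\delta}(\chi)$, by (P5) and the second moment bound given by (5.2).

So the limit exists and equals $\lim_{\delta\to0}\mathbf E\mu^{Q^\delta}(\chi)$. By (P3) and (P5), it has a locally bounded density $\mathcal G_Q$ that is conformally covariant with exponent $5/4$. Since the convergence holds along every approximating sequence, $\int\chi\,\mathcal G_Q$ is continuous in the marked points.

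*Step 2: the formula.* By covariance,
$$\mathcal G_Q(z)=|\psi_z'(z)|^{5/4}\,\mathsf g(\vartheta_1,\dots,\vartheta_4)\quad\text{almost everywhere.}$$
Here $\psi_z$ maps $Q$ to the unit disc, $z$ to $0$ and the corners to $e^{i\vartheta_j}$, and $\mathsf g\ge0$ is locally bounded.

Run the critical exploration from the $j$-th corner. Stop it before it approaches the other corners or the support of $\chi$. The sum in the statement, computed in the unexplored domain, is a bounded martingale. By Step 1 and (P4), the integral of $\chi$ against the density of the slit quad is a martingale for stopped $\mathrm{SLE}_6$.

Integrate this identity against a smooth test function of the marked points and differentiate at time $0$. We obtain the associated Itô equation in the sense of distributions. In radial coordinates, using the locality of $\mathrm{SLE}_6$, it reads
$$3\partial_j^2\mathsf g+\sum_{k\ne j}\cot\Big(\frac{\vartheta_k-\vartheta_j}2\Big)\partial_k\mathsf g+\frac54\,\mathsf g=0,\qquad j=1,\dots,4.\tag{5.3}$$
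The sum of these four equations is elliptic, so $\mathsf g$ is smooth.

The function $\mathsf g_0=\prod_{j<k}|\sin\frac{\vartheta_j-\vartheta_k}2|^{1/3}$ solves (5.3). This follows from the identity $(\cot v-\cot u)\cot(u-v)=1+\cot u\cot v$. Hence $\mathsf g/\mathsf g_0$ is a non-negative harmonic function for the generator
$$3\sum_k\partial_k^2+2\sum_k\sum_{j\ne k}\cot\Big(\frac{\vartheta_k-\vartheta_j}2\Big)\partial_k .$$
This is a circular Dyson Brownian motion, as in [HL]. Small gaps behave like Bessel processes of dimension $7/3$, so the particles never collide. The process has the finite invariant measure $\mathsf g_0^4\,d\vartheta$, so it is recurrent.

Therefore $\mathsf g/\mathsf g_0$ is constant. In half-plane coordinates, this is the stated formula. The constant is positive because, by arm separation, a site in the bulk of a square is pivotal with probability at least $c\alpha_4(\eta,1)$ [No]. ∎

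## 6. The limiting driving function has a regular drift

We now return to the exploration path, and we read positions in $\mathbb H$ through $\phi^{-1}$. Since $\phi$ is bi-Lipschitz on bounded sets, this affects arm estimates only by constants.

Fix a large $R$ and make the hexagons outside $\mathbb B(0,R)$ critical. The measure is then admissible. This cut-off is removed in Section 7.3.

An unforced crossing of an annulus by the path requires a monochromatic arm of unexplored hexagons. So (P1) implies the condition of Kemppainen and Smirnov. By [KS, Theorem 1.5 and Corollary 1.7], the pairs $(\gamma^\eta,W^\eta)$ are tight, and every limit $(\gamma,W)$ is a curve together with its driving function. We fix a subsequential limit and a coupling in which the convergence is almost sure. Let $(\mathcal F_t)$ be the usual augmentation of the filtration of $W$.

Let $x_1,x_2,\dots$ be the hexagons in the order in which the path reveals them, and let $\mathcal F_n^\eta$ be generated by the first $n$ of them. For an increasing event $\mathcal C$, let $M_n$ be its probability when the revealed hexagons are frozen and the others are sampled critically. Let $\pi_n(x)$ be the probability that $x$ is pivotal under the same law. If $p(x)$ is the parameter of $x$, then
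$$\mathbf E[M_{n+1}-M_n\mid\mathcal F_n^\eta]=\big(p(x_{n+1})-\tfrac12\big)\,\pi_n(x_{n+1})\ge0,\qquad M_n\le\mathbf P[\mathcal C\mid\mathcal F^\eta_n].\tag{6.1}$$

For a stopping time $\tau$ and $\rho>0$, write
$$\tau^\rho=(\tau+\rho^2)\wedge\inf\{t\ge\tau:|W_t-W_\tau|\ge\rho\}.$$

**Proposition 6.1.** *We have $W=\sqrt6B+A$, where $B$ is an $(\mathcal F_t)$-Brownian motion and $A$ is continuous, adapted and non-decreasing. For every finite stopping time $\tau$ and every $\rho\le1$,*
$$\mathbf E[A_{\tau^\rho}-A_\tau\mid\mathcal F_\tau]\le C\rho\,\Upsilon_\tau(i\rho)^c.\tag{6.2}$$

**Proof.** Fix a time $s$ and numbers $u,v\ge2\rho$. Let $U_t$ and $V_t$ be the Loewner flows started at time $s$ from $W_s-u$ and $W_s+v$. In the domain that is unexplored at time $s$, mark the corresponding prime ends. Let $\mathcal C$ be the event of an open crossing from the arc $(U_s,W_s)$ to the arc $(V_s,\infty)$.

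The unexplored quads converge in the sense of Section 5.2. By Corollary 5.3, the process $M_n$, indexed by capacity, converges uniformly on $[s,s^\rho]$ to
$$M_t=\mathsf F\Big(\frac{W_t-U_t}{V_t-U_t}\Big),\qquad \mathsf F'(\zeta)=c_{\mathsf F}\,\big(\zeta(1-\zeta)\big)^{-2/3}.$$
By (6.1), this is a bounded submartingale. The stopping time $s^\rho$ is almost surely continuous in $W$ for all but countably many $\rho$, and the remaining values follow by optional stopping.

Inverting $\mathsf F$ shows that $W$ is a semimartingale on $[s,s^\rho]$. Taking $s=0$ and $\rho\to\infty$, it is a semimartingale for all time. Write $W=W^{\rm m}+A$, with $W^{\rm m}$ a continuous local martingale and $A$ of finite variation. Put $d\nu=d\langle W\rangle-6\,dt$. Itô's formula gives
$$dM_t=c_{\mathsf F}\,\mu_t\Big[dW_t+\frac13\Big(\frac1{V_t-W_t}-\frac1{W_t-U_t}\Big)d\nu_t\Big],\qquad 
\mu_t=\frac{(V_t-U_t)^{1/3}}{\big[(W_t-U_t)(V_t-W_t)\big]^{2/3}} .\tag{6.3}$$
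Hence, almost surely and for all rational choices of $s,u,v,\rho$,
$$dA+\frac13\Big(\frac1{V-W}-\frac1{W-U}\Big)d\nu\ge0\quad\text{on }[s,s^\rho].$$

Given any $t>0$, take $u=1$, $v$ small, $\rho=v/4$, and $s<t$ so close to $t$ that $t<s^\rho$. The coefficient of $d\nu$ is then as large as we wish near $t$. Exchanging $u$ and $v$ makes it as negative as we wish. Taking densities with respect to $|dA|+|d\nu|$, we conclude that $\nu=0$ and $dA\ge0$. Lévy's theorem gives $W^{\rm m}=\sqrt6B$.

For (6.2), take $u=v=2\rho$. Then $\mu_t\ge c/\rho$ on $[s,s^\rho]$. The quad at time $s$ is a conformal square. Since $\phi'$ is bounded, its size $d$ in Corollary 5.3 is at most $C\Upsilon_s(i\rho)$. By (6.1), (6.3) and that corollary,
$$\mathbf E[A_{s^\rho}-A_s\mid\mathcal F_s]\le C\rho\,\mathbf E[M_{s^\rho}-M_s\mid\mathcal F_s]\le C\rho\,\Upsilon_s(i\rho)^c.$$
To pass from $s$ to a stopping time, approximate it from above by discrete stopping times and use Fatou's lemma. ∎

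**Proposition 6.2.** *The drift $A$ is regular.*

**Proof.** Fix $\rho$. Suppose that the right side of (6.2) is at most $\kappa\rho$ before a stopping time $\bar\tau$, where $\kappa$ is small. Iterate the map $\tau\mapsto\tau^\rho$. By Markov's inequality, each step that starts before $\bar\tau$ has the full length $\rho^2$ with conditional probability at least $c$. Therefore $\tilde A=A_{\cdot\wedge\bar\tau}$ satisfies
$$\mathbf E[\tilde A_{\tau+\rho^2}-\tilde A_\tau\mid\mathcal F_\tau]\le C\kappa\rho.\tag{6.4}$$

We use this twice. First, Brownian motion started at $f_t(i\rho)$ hits $\gamma[t,t+\rho^2]$, no later than it leaves $H_t$, with probability at least $c$. So Beurling's estimate gives
$$\Upsilon_t(i\rho)\le C\operatorname{diam}\gamma[t,t+\rho^2],$$
which tends to $0$ locally uniformly in $t$. Let $\bar\tau$ be the first time at which $\sup_{\rho\le\rho_0}\Upsilon_t(i\rho)$ exceeds a small constant. Then $\bar\tau\to\infty$ as $\rho_0\to0$. By (6.4), Lemma 2.3 applies to $\sqrt6B+\tilde A$. Thus $\sup_{t\le T}\Upsilon_t(i\rho)=O(\rho^{\mathsf b})$ almost surely, for every $T$.

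Second, let $\bar\tau$ be the first time at which $\sup_{\rho\le1}\rho^{-\mathsf b}\Upsilon_t(i\rho)$ exceeds $K$. Then $\bar\tau\to\infty$ as $K\to\infty$. For small $\rho$, (6.4) now holds with $\kappa=C_K\rho^{2\epsilon}$, for some $\epsilon>0$. The energy inequality for increasing processes gives
$$\mathbf E\big[(\tilde A_{s+\delta}-\tilde A_s)^n\big]\le n!\,\big(C_K\delta^{1/2+\epsilon}\big)^n$$
for all $n$ and small $\delta$. Kolmogorov's criterion concludes the proof. ∎

## 7. Proof of the main theorem

### 7.1 Evaluating the discrete drift in advance

Let $\mathcal C$ now be the event of an open crossing from $[-R,0]$ to $[R,\infty)$. Let $\tau_x$ be the number of hexagons revealed before $x$. Put $a^x=\frac q2\pi_{\tau_x}(x)$, with $a^x=0$ if $x$ is never revealed. By (6.1), the total compensator of $M_n$ is $a_\infty=\sum_{|x|<R}a^x$. Since $0\le M_n\le1$, the energy inequality gives
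$$\mathbf E[a_\infty^2]\le2.\tag{7.1}$$

Use the squares and balls of Section 2.3. Let $\sigma_x\le\tau_x$ be the step at which the path enters the ball attached to $x$. Put $b^x=\frac q2\pi_{\sigma_x}(x)$, with $b^x=0$ if $\sigma_x=\infty$. Call $x$ **delayed** if the path leaves $\mathbb B(x,\sqrt\varepsilon)$ between steps $\sigma_x$ and $\tau_x$.

**Lemma 7.1.** *Let the sums range over $|x|<R/2$. If $\varepsilon$ is small compared with $h^2$ and $\eta$ is small enough, then*
$$\mathbf E\sum_{\operatorname{Im}x\le h}a^x\le Ch^c,\qquad 
\mathbf E\sum_{\operatorname{Im}x>h}\Big(a^x\mathbf 1_{x\text{ delayed}}+\big|\mathbf E[a^x\mid\mathcal F^\eta_{\sigma_x}]-b^x\big|\Big)\le C_h\,\varepsilon^c .$$

**Proof.** Let the path explore $\omega\vee\mathbf 1_{\mathcal X}$. Let $\omega^{(n)}\in\Omega$ agree with this configuration on $x_1,\dots,x_n$ and with $\omega$ elsewhere. Let $I_n$ be the indicator that $x$ is pivotal in $\omega^{(n)}$. Then $\pi_n(x)=\mathbf E[I_n\mid\mathcal F_n^\eta]$ for $n\le\tau_x$.

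The path decides $\mathcal C$ in finitely many steps. So if $\tau_x=\infty$, then $I_n$ is eventually $0$, and we put $I_{\tau_x}=0$.

*The boundary layer.* Let $x$ be pivotal and at height $v$. It has four arms up to distance $cv$. It also has a closed arm to $(-\infty,-R]$, and this arm is closed in $\omega$. By (P3) and (P4), the first sum is at most
$$C\int_0^hv^{3/10}\,\alpha_4(v\vee\eta,1)^{-1}\,dv+o(1)\le Ch^c,$$
because $\frac3{10}-\frac54>-1$.

*Delayed sites.* Let $\operatorname{Im}x>h$. Let $\mathcal E_x$ be the event that, for some $n\le\tau_x$, we have $I_n=1$ and the path leaves $\mathbb B(x,\sqrt\varepsilon)$ between steps $\sigma_x$ and $n$.

Colour the four boundary arcs alternately. On $\mathcal E_x$, four disjoint interfaces of $\omega^{(n)}$ join $x$ to the four corners. The one that starts at $0$ extends the explored path. It therefore crosses the annulus of radii $5\varepsilon$ and $\sqrt\varepsilon$ around $x$ at least three times. So this annulus contains six alternating arms.

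In particular, it contains four alternating arms of a configuration in $\Omega$ and, disjointly, a closed arm of $\omega$. Apply Reimer's inequality [Re] to the product measure of $(\omega,\mathcal X)$, and then use (P1) and (P3). There are also four arms inside this annulus, and outside it up to distance $ch$. By independence and (P2),
$$\mathbf P[\mathcal E_x]\le C_h\,\varepsilon^c\,\alpha_4(\eta,1).$$

*Changes of pivotality.* Suppose that $I_{\sigma_x}\ne I_{\tau_x}$ and that $\mathcal E_x$ fails. Then some revealed hexagon $x'\in\mathcal X\cap\mathbb B(x,2\sqrt\varepsilon)$ changes $I_n$, so $x'$ is linked to $x$. By (5.1) and (5.2), this has probability at most $C_h\varepsilon^{1/3}\alpha_4(\eta,1)$.

The expectation of the summand in the second sum is at most $\frac q2\big(\mathbf P[\mathcal E_x]+\mathbf P[I_{\sigma_x}\ne I_{\tau_x}]\big)$. There are $O(\eta^{-2})$ sites, and $q\,\alpha_4(\eta,1)=O(\eta^2)$. This proves the second bound. ∎

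### 7.2 Identification of the drift

By Proposition 6.2, the process $\theta$ is defined for the limit. Put
$$\varsigma_R=\inf\{t:|W_t|\vee\sqrt t\ge R/10\}.$$
Up to this time, the curve stays in $\mathbb B(0,R/4)$.

**Proposition 7.2.** *Equation (1.2) holds on $[0,\varsigma_R]$, with $c_\star=c_{\rm piv}/(2c_\pi c_{\mathsf F})$.*

**Proof.** Let $U_t=g_t(-R)$ and $V_t=g_t(R)$, and define $M_t$ and $\mu_t$ as in Section 6. Consider test processes
$$\Phi_t=\Phi^0\,\chi_1(t)\,\chi_2\Big(\sup_{u\le t}|W_u|\Big).$$
Here $\Phi^0$ is a bounded continuous function of $W|_{[0,s]}$, the function $\chi_1$ is $C^1$ with compact support in $(s,R^2/100)$, and $\chi_2$ is Lipschitz and vanishes on $[R/10,\infty)$. We use the same letter for the discrete version, indexed by steps.

These processes are bounded and have uniformly bounded variation. Summation by parts, (6.1) and (6.3) give
$$c_{\mathsf F}\,\mathbf E\int\Phi_t\,\mu_t\,dA_t=\mathbf E\int\Phi_t\,dM_t=\lim_{\eta\to0}\mathbf E\sum_x\Phi_{\tau_x}a^x.\tag{7.2}$$

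Let $h=h(\varepsilon)\to0$ so slowly that the bounds in Lemma 7.1 tend to $0$. We make three replacements in the last expectation. Each has an error that vanishes when $\eta\to0$ and then $\varepsilon\to0$.

1. Restrict the sum to $\operatorname{Im}x>h$, by Lemma 7.1.
2. Replace $\Phi_{\tau_x}$ by $\Phi_{\sigma_x}$. Delayed sites are handled by Lemma 7.1. For the other sites, the path has diameter at most $2\sqrt\varepsilon$ between the two steps. The limit curve is nowhere locally constant, so the elapsed capacity is uniformly small in probability. Now use the continuity of $\Phi$ and (7.1).
3. Replace $a^x$ by $\mathbf E[a^x\mid\mathcal F^\eta_{\sigma_x}]$, which costs nothing, and then by $b^x$, by Lemma 7.1.

Choose the radius of the balls so that their hitting times are almost surely continuous at $\gamma$. This excludes only countably many radii. Apply Proposition 5.4 to each square at its hitting time. It applies to indicators of squares, since the pivotal densities are locally uniformly bounded. We find that $\sum\Phi_{\sigma_x}b^x$ converges boundedly, as $\eta\to0$, to
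$$\mathcal Y_\varepsilon=\frac{\lambda c_{\rm piv}}2\int_{\operatorname{Im}z>h}\Phi_{\sigma_z}\,m(z)\,|g_{\sigma_z}'(z)|^{5/4}\,G_{(U,W,V)_{\sigma_z}}\big(g_{\sigma_z}(z)\big)\,dz .$$

At time $\sigma_z$, the point $z$ is joined to the tip by a segment of length at most $4\varepsilon$ in $H_{\sigma_z}$. Beurling's estimate gives $|Z_{\sigma_z}(z)|\le C\sqrt\varepsilon$. The integrand is therefore
$$\Phi_{\sigma_z}\,m(\gamma_{\sigma_z})\,\mu_{\sigma_z}\,G_{\sigma_z}(z)\,(1+o(1)).$$
By Proposition 2.5(ii),
$$\mathcal Y_\varepsilon\longrightarrow\frac{\lambda c_{\rm piv}}{2c_\pi}\int\Phi_t\,\mu_t\,m(\gamma_t)\,d\theta_t\qquad\text{in probability.}\tag{7.3}$$

This convergence also holds in $L^1$. Indeed, let $\zeta\ge0$ be square integrable. By Doob's inequality and (7.1),
$$\mathbf E\Big[\zeta\sum_x\mathbf E[a^x\mid\mathcal F_{\sigma_x}^\eta]\Big]\le\mathbf E\Big[a_\infty\sup_n\mathbf E[\zeta\mid\mathcal F_n^\eta]\Big]\le2\sqrt2\,\|\zeta\|_2 .$$
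So this sum is bounded in $L^2$. By Lemma 7.1, it differs from $\sum b^x$ by a quantity that is small in $L^1$. Hence $\mathcal Y_\varepsilon$ is uniformly integrable as $\varepsilon\to0$.

Combining (7.2) and (7.3) gives
$$\mathbf E\int\Phi_t\,\mu_t\,\big(dA_t-c_\star\lambda\,m(\gamma_t)\,d\theta_t\big)=0$$
for all test processes. Thus $\int\chi_2\,\mu\,(dA-c_\star\lambda\,m(\gamma)\,d\theta)$ is a continuous martingale of finite variation on $[0,R^2/100)$, and it vanishes. Since $\mu>0$ and $\chi_2$ is arbitrary, the proposition follows. ∎

### 7.3 Removing the cut-off

**Proof of Theorem 1.3.** Consider the original model, without cut-off. We first check that $(\gamma^\eta,W^\eta)$ is tight. If $D$ is bounded, the measure is admissible and [KS] applies directly.

If $D=\mathbb H$, consider the unit squares resting on the real line. Independently, and with probability at least $c(\lambda)$, each has a vertical crossing of the colour of the boundary below it. The path cannot cross such a crossing, so it must go over it. With probability tending to $1$ as $R\to\infty$, a path that reaches $|\operatorname{Re}z|=R/2$ has therefore reached height $1$ above at least $cR$ squares. Its half-plane capacity is then at least $cR$ [LLN]. Its height at time $t$ is at most $2\sqrt t$.

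So on any bounded time interval, the path agrees with the cut-off path with high probability when $R$ is large. Tightness follows.

In both cases, each subsequential limit agrees in law, up to $\varsigma_R$, with a subsequential limit of the cut-off model. Since $\varsigma_R\to\infty$, Propositions 6.1, 6.2 and 7.2 show that it solves (1.2) with a regular drift.

We thus have weak existence for (1.2), and Proposition 4.1 gives pathwise uniqueness. By the Yamada–Watanabe theorem, in the general form of [Ku], the solution is strong and its law is unique. This proves (i). All subsequential limits have this law, which proves (ii). ∎

**Proof of Corollary 1.4.** By (P1) around $\phi(\infty)$, the limit curve hits one of the two half-lines at a finite time. Put
$$\zeta_t=\frac{W_t-g_t(-u)}{g_t(1)-g_t(-u)}.$$
At that time, $\zeta_t$ tends to $1$ if the curve hits $[1,\infty)$, and to $0$ otherwise.

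Stop the exploration when $\zeta_t$ leaves $(\varepsilon,1-\varepsilon)$, for a generic $\varepsilon$. By Lemma 5.1, the conditional crossing probability is then within $C\varepsilon^c+o(1)$ of $1$ or of $0$, according to the side of exit. Let $\eta\to0$, using Theorem 1.3, and then let $\varepsilon\to0$. ∎

## 8. Remaining questions

Theorem 1.2 interprets (1.1) through Riemann sums averaged over the position of the grid. We have not proved convergence along a single fixed sequence of partitions. Uniqueness is proved among regular drifts, a class that contains every percolation limit.

The constants $c_\star,\mathsf c_0,\mathsf c_1$ are not evaluated, and Corollary 1.4 is a representation rather than a closed formula. Finally, our results concern a fixed $\lambda$. Solving (1.2) for several values of $\lambda$ with one Brownian motion couples the interfaces, but we do not claim that this is the monotone coupling of [GPS18].

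## Bibliography

[BBK] M. Bauer, D. Bernard, K. Kytölä. LERW as an example of off-critical SLEs. arXiv:0712.1952.

[CF] F. Camia, Y. Feng. Conformally covariant probabilities, operator product expansions, and logarithmic correlations in two-dimensional critical percolation. arXiv:2407.04246.

[CN] F. Camia, C. M. Newman. Critical percolation exploration path and SLE₆: a proof of convergence. *Probab. Theory Related Fields* 139 (2007).

[CW] D. Chelkak, Y. Wan. On the convergence of massive loop-erased random walks to massive SLE(2) curves. *Electron. J. Probab.* 26 (2021).

[Fe] Y. Feng. Near-critical Ising interfaces in the thermal direction: absolute continuity with respect to SLE₃. arXiv:2610.32860.

[GPS13] C. Garban, G. Pete, O. Schramm. Pivotal, cluster, and interface measures for critical planar percolation. *J. Amer. Math. Soc.* 26 (2013).

[GPS18] C. Garban, G. Pete, O. Schramm. The scaling limits of near-critical and dynamical percolation. *J. Eur. Math. Soc.* 20 (2018), 1195–1268.

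[HL] V. O. Healey, G. F. Lawler. N-sided radial Schramm–Loewner evolution. *Probab. Theory Related Fields* 181 (2021).

[Ke] H. Kesten. Scaling relations for 2D-percolation. *Comm. Math. Phys.* 109 (1987).

[KS] A. Kemppainen, S. Smirnov. Random curves, scaling limits and Loewner evolutions. *Ann. Probab.* 45 (2017).

[Ku] T. G. Kurtz. Weak and strong solutions of general stochastic models. *Electron. Commun. Probab.* 19 (2014).

[LLN] S. Lalley, G. Lawler, H. Narayanan. Geometric interpretation of half-plane capacity. *Electron. Commun. Probab.* 14 (2009).

[LS] G. F. Lawler, S. Sheffield. A natural parametrization for the Schramm–Loewner evolution. *Ann. Probab.* 39 (2011).

[MS] N. Makarov, S. Smirnov. Off-critical lattice models and massive SLEs. *XVIth International Congress on Mathematical Physics* (2010).

[MSY] V. Margarint, A. Shekhar, Y. Yuan. On Loewner chains driven by semimartingales and complex Bessel-type SDEs. arXiv:2106.15429.

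[No] P. Nolin. Near-critical percolation in two dimensions. *Electron. J. Probab.* 13 (2008).

[NW] P. Nolin, W. Werner. Asymmetry of near-critical percolation interfaces. *J. Amer. Math. Soc.* 22 (2009).

[Pa] L. Papon. Massive SLE₄ and the scaling limit of the massive harmonic explorer (2025).

[Re] D. Reimer. Proof of the van den Berg–Kesten conjecture. *Combin. Probab. Comput.* 9 (2000).

[RS] S. Rohde, O. Schramm. Basic properties of SLE. *Ann. of Math.* 161 (2005).

[RV] F. Russo, P. Vallois. The generalized covariation process and Itô formula. *Stochastic Process. Appl.* 59 (1995).

[Sm] S. Smirnov. Critical percolation in the plane: conformal invariance, Cardy's formula, scaling limits. *C. R. Acad. Sci. Paris* 333 (2001).

[SS] O. Schramm, S. Smirnov. On the scaling limits of planar percolation. *Ann. Probab.* 39 (2011).

[SW] S. Smirnov, W. Werner. Critical exponents for two-dimensional percolation. *Math. Res. Lett.* 8 (2001).

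[VL] F. Johansson Viklund, G. F. Lawler. Almost sure multifractal spectrum for the tip of an SLE curve. *Acta Math.* 209 (2012).

[VRW] F. Johansson Viklund, S. Rohde, C. Wong. On the continuity of SLE(κ) in κ. arXiv:1206.1956.

[Ya] C.-L. Yao. The loop-ensemble scaling limits of near-critical percolation in the plane. arXiv:2611.15209.

[Zh] D. Zhan. Two-curve Green's function for 2-SLE: the interior case. *Comm. Math. Phys.* 375 (2020).
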